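\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\T}{^{\mathsf T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\rep}{rep}

\title{Exact quantum algorithms save half of the queries\\ for almost all Boolean functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ambainis, Gruska and Zheng proved that almost all $n$-bit Boolean functions have
\emph{exact quantum query complexity} at most $n-1$, while the known lower bound is $n/2$.
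We show that the lower bound is the truth up to lower-order terms. More precisely, all but an
$\exp(-2^{n^{3/5}})$ fraction of the $n$-bit Boolean functions can be computed with certainty using
$n/2+O(n^{4/5}\log^2 n)$ quantum queries. For almost all functions, therefore, exact quantum
algorithms are asymptotically as good as bounded-error ones, and twice as good as classical ones.
\end{abstract}

\section{Introduction}

A \emph{quantum query algorithm} learns about its input only through an oracle, and its cost is the
number of oracle calls (see \cite{BdW02}). When a constant error probability is permitted, the cost
of a typical Boolean function is known. Van Dam's oracle interrogation \cite{vD98} recovers an
entire $n$-bit input with $n/2+O(\sqrt n)$ queries, and Ambainis, Ba\v ckurs, Smotrovs and de Wolf
\cite{ABSW13} showed that almost all functions need $n/2-o(n)$.

\emph{Exact} algorithms, which may never err, are harder to design. Superlinear advantages over
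classical algorithms are known for specially constructed total functions \cite{Amb13,Ye26}.
But there is no exact version of oracle interrogation, since the exact quantum query complexity
$Q_E$ of $\mathrm{AND}_n$ is $n$ \cite{BBC01}.

Following computations of Montanaro, Jozsa and Mitchison \cite{MJM15} for small $n$, Ambainis,
Gruska and Zheng \cite{AGZ14} proved that only the functions isomorphic to $\mathrm{AND}_n$ have
$Q_E(f)=n$. Together with the polynomial method \cite{BBC01}, this gives
\[
  n/2\le Q_E(f)\le n-1
\]
for almost all $f$. To our knowledge neither bound has been improved since. Related quantities,
such as the non-deterministic and rational degrees of random functions, have been studied
\cite{RS26}, but they bound $Q_E$ only from below. In this paper we close the gap up to
lower-order terms: for almost all $f$,
\[
  n/2\le Q_E(f)\le n/2+O(n^{4/5}\log^2 n).
\]

We describe algorithms by Gram matrices, following Barnum, Saks and Szegedy \cite{BSS03}, and we
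start from van Dam's idea of querying a superposition of parities. The idea that a positive definite
Gram matrix can absorb a small error exactly appears in work of Belovs and Yolcu
\cite[Sec.~7.5]{BY23} on Las Vegas complexity. It also underlies a recent correction lemma of Xu,
Xue, Zhang and Wu \cite{XXZW26} for worst-case complexity. For total functions their conversion
asks for an error that is doubly exponentially small in $n$, which oracle interrogation does not
provide.

The difficulty is that our Gram matrices are forced to be singular in a way that depends on $f$.
Let $\psi_x$ be the state of an exact $T$-query algorithm after $t$ queries. We may finish the
computation, apply the phase $(-1)^{f(x)}$, and undo the last $T-t$ queries. So $\psi_x$ has degree
at most $t$ in $x$, and $(-1)^{f(x)}\psi_x$ has degree at most $2T-t$. When $T$ is close to $n/2$,
the second condition is in force during almost the whole computation. A correction at the end
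cannot meet it.

The proof has four stages. First we show that, for a random $f$, the two degree conditions hardly
interfere with each other, and we define a path of \emph{standard} Gram matrices that obey both.
Second, we show that small errors can be moved along this path exactly, almost without growth, and
removed at its end. Third, we show that the path can be traversed approximately in $n/2+o(n)$
queries. Finally we run these procedures in parallel so that the errors cancel.

Section~2 fixes notation and recalls the tools we use. Sections~3, 4 and 5 carry out the first
three stages. The main theorem is proved in Section~6, and Section~7 concludes.

\section{Preliminaries}

\subsection{Boolean functions}

Let $f:\{0,1\}^n\to\{0,1\}$. We work in the real space with coordinates indexed by
$x\in\{0,1\}^n$. Let $F$ be the diagonal matrix with entries $(-1)^{f(x)}$. For $U\subseteq[n]$,
let $X_U$ be the diagonal matrix with entries $(-1)^{\sum_{i\in U}x_i}$. We use two orthonormal
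bases indexed by subsets of $[n]$:
\[
  e_A=2^{-n/2}X_A\mathbf 1,\qquad \varphi_S=Fe_S ,
\]
where $\mathbf 1$ is the all-ones vector. With $\oplus$ denoting symmetric difference,
$X_Ue_A=e_{A\oplus U}$ and $X_U\varphi_S=\varphi_{S\oplus U}$. Put $d(S)=\min\{|S|,n-|S|\}$.

A real function $g$ on subsets of $[n]$ is identified with the matrix defined by $ge_A=g(A)e_A$.
Thus $\tr g=\sum_A g(A)$. We write $g^U(A)=g(A\oplus U)$, so that $X_Ug=g^UX_U$. The indicator of a
family $I$ is $1_I$, and $I\oplus U=\{A\oplus U:A\in I\}$. A vector \emph{lives on} $I$ if it is in
the span of the $e_A$ with $A\in I$. A symmetric matrix is \emph{supported on} a subspace if its
range lies in that subspace.

We write $\|\cdot\|$ for the Euclidean and operator norms. For a positive function $\omega$, a
vector $v$ and a matrix $E$, put
\[
  |v|_\omega=\|\omega^{-1/2}v\|,\qquad \|E\|_\omega=\|\omega^{-1/2}E\,\omega^{-1/2}\|.
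\]

\subsection{Exact query algorithms and Gram matrices}

A query maps $|i,z\rangle$ to $(-1)^{x_i}|i,z\rangle$, where $0\le i\le n$ and $x_0=0$. Arbitrary
input-independent unitaries are applied between queries. $Q_E(f)$ is the least number of queries
after which a measurement gives $f(x)$ with certainty for every $x$. $D(f)$ is the deterministic
query complexity.

\begin{definition}
Write $\rho\xrightarrow{1}\rho'$ if there are matrices $\rho_U\succeq0$, indexed by the sets with
$|U|\le1$, such that $\rho=\sum_U\rho_U$ and $\rho'=\sum_UX_U\rho_UX_U$. Write
$\rho\xrightarrow{t}\rho'$ for a chain of $t$ such conversions.
\end{definition}

Conversions of equal length can be added, and they can be multiplied by nonnegative scalars. Every
$\rho\succeq0$ can \emph{wait}, that is, $\rho\xrightarrow{1}\rho$. Applying the elements of $U$
one at a time, we see that for any $\rho_U\succeq0$,
\begin{equation}\label{round}
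  \sum_{|U|\le t}\rho_U\ \xrightarrow{\ t\ }\ \sum_{|U|\le t}X_U\rho_UX_U .
\end{equation}

\begin{lemma}[\cite{BSS03}]\label{bss}
If $c\,e_\emptyset e_\emptyset\T\xrightarrow{T}\rho$ for some $c>0$, and $F\rho F=\rho$, then
$Q_E(f)\le T$.
\end{lemma}

\begin{proof}
Scale so that the first matrix is the all-ones matrix, which is the Gram matrix of the initial
states. Suppose the current states have Gram matrix $\sum_{i=0}^n\rho_i$, and let
$(\psi_{x,i})_x$ have Gram matrix $\rho_i$. Families with equal Gram matrices differ by an
isometry, so we can pass to the states $\sum_i|i\rangle\psi_{x,i}$ without a query. One query then
performs the conversion. At the end $\rho(x,y)=0$ whenever $f(x)\ne f(y)$, so the final states for
the two values of $f$ span orthogonal subspaces.
\end{proof}

\subsection{Parameters and probabilistic tools}

Throughout, $n$ is sufficiently large and
\[
  K=\lceil n^{3/5}\rceil,\qquad \lambda=K/n,\qquad \kappa=n^{-3/5},\qquad
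  w=\lfloor n^{4/5}\ln n\rfloor+\tfrac14 .
\]
All implicit constants are absolute. A quantity is \emph{small} if its absolute value is at most
$\exp(-\Omega(\ln^2n))$, and \emph{negligible} if it is at most $\exp(-\Omega(w^2/n))$. Negligible
quantities are small. A small quantity remains small when multiplied by $n^{O(1)}$. Since
$K\ln n=o(w^2/n)$, a negligible quantity remains negligible when multiplied by $n^{O(K)}$.

Let $\xi$ be a sum of independent variables, each within distance $1$ of its mean, and suppose that
$\xi$ has variance at most $2\gamma n$, where $\gamma\ge\kappa$. By Bernstein's inequality,
\begin{equation}\label{bern}
  \Pr[\,|\xi-\Ex\xi|\ge\gamma w\,]\le2\exp(-\gamma w^2/(5n)),\quad\text{which is small.}
\end{equation}

We also use two results on independent uniform signs $\varepsilon_x,\varepsilon'_x$.
\begin{enumerate}
\item (Tropp \cite{Tro12}.) Let $B_x$ be fixed $d_1\times d_2$ matrices, and let
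$v\ge\max\{\|\sum_xB_xB_x\T\|,\|\sum_xB_x\T B_x\|\}$. Then
$\Pr[\,\|\sum_x\varepsilon_xB_x\|>s\sqrt v\,]\le(d_1+d_2)e^{-s^2/2}$ for $s>0$.
\item (de la Pe\~na and Montgomery-Smith \cite{dPM95}.) There is a constant $c_0$ such that, for
fixed matrices $B_{xy}$ and all $s>0$,
\[
  \Pr\Big[\Big\|\sum_{x\ne y}\varepsilon_x\varepsilon_yB_{xy}\Big\|\ge s\Big]\le
  c_0\Pr\Big[c_0\Big\|\sum_{x\ne y}\varepsilon_x\varepsilon'_yB_{xy}\Big\|\ge s\Big].
\]
\end{enumerate}

\section{Typical Boolean functions}

\subsection{The property of random functions}

A \emph{cell} is a family of the form $\{A:|A|=a,\ A\cap W=W_0\}$.

\begin{definition}
We call $f$ \emph{typical} if the following holds for every cell $\Gamma$ and every family
$\cF=\{S:d(S)<k\}$. If $\Pi$ is the projector onto the span of the $\varphi_S$ with $S\in\cF$, then
\[
  \big\|\,2^n\,\Pi1_\Gamma\Pi-|\Gamma|\,\Pi\,\big\|\le8^K\big(\sqrt{|\Gamma||\cF|}+|\cF|\big).
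\]
\end{definition}

This is the only property of $f$ that the algorithm needs. A related norm estimate, with the
opposite purpose, is the core of the lower bound in \cite{ABSW13}.

\begin{lemma}\label{typical}
A uniformly random $f$ is typical with probability at least $1-\exp(-2^K)$.
\end{lemma}

\begin{proof}
Fix nonempty $\Gamma$ and $\cF$. Put $c=|\Gamma|/2^n$, $q=|\cF|/2^n$, $P=1_\cF$ and
$H=1_\Gamma-c\,\Id$. Then $\Pi=FPF$, and we must bound $2^n\|PFHFP\|$. In the coordinates $x$, the
matrix $H$ has zero diagonal, $\|H\|\le1$, and its columns have squared norm $c(1-c)\le c$. The
columns $p_x$ of $P$ satisfy $\|p_x\|^2=q$ and $\sum_xp_xp_x\T=P$.

Put $s=2^K$ and $\eta=2^{n+1}e^{-s^2/2}$. For a fixed square matrix $B$ with columns $b_x$, apply
Tropp's inequality to $PFB\T=\sum_xF_{xx}p_xb_x\T$. Except with probability $\eta$,
\begin{equation}\label{series}
  \|PFB\T\|\le s\max\{\max_x\|b_x\|,\ \sqrt q\,\|B\|\}.
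\end{equation}
Let $F'$ be an independent copy of $F$, and take $B=PF'H$. By \eqref{series} for $F'$ and $H$, we
have $\|B\|\le s\max\{\sqrt c,\sqrt q\}$ except with probability $\eta$. Each column
$b_x=\sum_yF'_{yy}H_{yx}p_y$ has norm at most $s\sqrt{qc}$ except with probability $\eta$, again by
Tropp's inequality. Conditioning on $F'$ and using \eqref{series}, we get
\[
  \|PFHF'P\|\le s^2(\sqrt{qc}+q)
\]
except with probability $(2^n+2)\eta$. Since $H$ has zero diagonal, the decoupling inequality lets
us replace $F'$ by $F$ at the cost of constant factors, and $2c_0s^2\le8^K$. There are $2^{O(n)}$
pairs $(\Gamma,\cF)$, so a union bound completes the proof.
\end{proof}

From now on $f$ is a fixed typical function.

\subsection{Standard Gram matrices}

To each $\tau\in[w/n,1/2]$ we associate the distribution
$\omega(A)=\tau^{|A|}(1-\tau)^{n-|A|}$ and the families
\begin{align*}
  I&=\{A:\big||A|-\tau n\big|\le w\}, & C&=\{A:\big||A|-\tau n\big|\le w/100\},\\
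  \cS&=\{S:d(S)<\tau n-w\}, & \cS^+&=\{S:d(S)<\tau n-w+10K\}.
\end{align*}
Let $R$ and $R^+$ be the projectors onto the spans of the $\varphi_S$ with $S\in\cS$ and
$S\in\cS^+$, respectively. Put $h=\omega1_C$. By Hoeffding's inequality, $1-\tr h$ is negligible.

\begin{definition}
Let $\cA$ be the space of vectors $v$ that live on $I$ and satisfy $Rv=0$. Let $P$ be the projector
onto $\omega^{-1/2}\cA$. The \emph{standard matrix} for $\tau$ is $\sigma=\omega^{1/2}P\omega^{1/2}$.
\end{definition}

Clearly $0\preceq\sigma\preceq\omega$, and
\begin{equation}\label{dominate}
  \pm E\preceq\|E\|_\omega\,\sigma\qquad\text{for every symmetric $E$ supported on $\cA$.}
\end{equation}
For $\tau=w/n$ the family $\cS$ is empty, and $\sigma=\omega1_I$ can be prepared with at most $2w$
queries. For $\tau=1/2$ the family $\cS$ is the complement of $I$, so $F\cA=\cA$ and
$F\sigma F=\sigma$. Our task is to get from the first of these matrices to the second.

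Call a function $g$ \emph{admissible} if it vanishes outside $I$, satisfies
$|g|\le n^{O(K)}\omega$, and depends only on $|A|$ and $A\cap W$ for some set $W$ of size $O(K)$.

\begin{lemma}\label{iso}
If $g$ is admissible, then $\|2^nR^+gR^+-(\tr g)R^+\|$ is negligible.
\end{lemma}

\begin{proof}
Let $\zeta=|\cS^+|\max_{A\in I}\omega(A)$. If $A\in I$ and $|S|<\tau n-w+10K$, then
$|A|\ge|S|-10K$. Since $1/n\le\tau/(1-\tau)\le1$, this gives $\omega(A)\le n^{10K}\omega(S)$. Hence
\[
  \zeta\le2n^{10K}\Pr[\mathrm{Bin}(n,\tau)<\tau n-w+10K]\le2n^{10K}e^{-w^2/n},
\]
which is negligible. The function $g$ is a combination of at most $(n+1)2^{|W|}$ indicators of
cells $\Gamma\subseteq I$. On such a cell $\omega$ has a constant value
$\omega_\Gamma\le1/|\Gamma|$, and the coefficient is at most $n^{O(K)}\omega_\Gamma$ in absolute
value. As $f$ is typical, each cell contributes at most $n^{O(K)}(\sqrt\zeta+\zeta)$.
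\end{proof}

If $g$ is admissible then so is $g^2/\omega$. Therefore
\begin{equation}\label{factor}
  \|2^{n/2}\omega^{-1/2}gR^+\|^2\le\tr(g^2/\omega)+\text{negligible}.
\end{equation}
In particular, taking $g=\omega1_I$,
\begin{equation}\label{bessel}
  \|R^+v\|^2\le2^{1-n}|v|_\omega^2\qquad\text{for every $v$ that lives on $I$.}
\end{equation}

Let $m\ge0$ be admissible, with $\tr m\le1$ and $1-\tr(m1_C)$ negligible. Let
$\cF\subseteq\cS^+$, and let $\Pi$ project onto the span of the $\varphi_S$ with $S\in\cF$. By
Lemma~\ref{iso}, $\Pi m\Pi$ is invertible on the range of $\Pi$, and $2^{-n}(\Pi m\Pi)^{-1}$ is
negligibly close to $\Pi$. Define the Schur complement
\[
  \cut(m,\cF)=m-m\Pi(\Pi m\Pi)^{-1}\Pi m .
\]
It equals $m^{1/2}(\Id-\Pi')m^{1/2}$, where $\Pi'$ projects onto the range of $m^{1/2}\Pi$. So it is
positive semidefinite, it is annihilated by $\Pi$, and its columns live on $\{A:m(A)>0\}$. In
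particular, $\sigma=\cut(\omega1_I,\cS)$. Applying \eqref{factor} to $m$, $m1_C$ and $m-m1_C$ shows that
\begin{equation}\label{cutapprox}
  \big\|\cut(m,\cF)-m+2^n(m1_C)\Pi(m1_C)\big\|_\omega\quad\text{is negligible.}
\end{equation}

\subsection{Neighbouring standard matrices}

Let $\tau,\tau'\in[w/n,1/2]$ satisfy $|\tau-\tau'|\le\lambda$, in either order. The objects
associated with $\tau'$ are written $\omega',I',\cS',\cA',\sigma'$. Every $t$ between $\tau$ and
$\tau'$ has $t(1-t)\ge\tau/4$. Integrating
$\frac{d}{dt}\ln\big(t^{|A|}(1-t)^{n-|A|}\big)=\frac{|A|-tn}{t(1-t)}$ gives
\begin{equation}\label{ratio}
  \Big|\ln\frac{\omega(A)}{\omega'(A)}\Big|\le\frac{4|\tau-\tau'|}{\tau}\Big(\big||A|-\tau n\big|+K\Big).
\end{equation}
Call a set $U$ \emph{short} if $|U|\le4K$. By \eqref{ratio}, and because flipping one element
changes these weights by a factor of at most $n$, the functions $\omega$, $\omega^U$, $\omega'$ and
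$\omega'^{\,U}$ agree on $I$ up to factors $n^{O(K)}$ when $U$ is short.

For short $U$, put
\[
  I_U=I\cap(I'\oplus U),\qquad \cS_U=\cS\cup(\cS'\oplus U),\qquad \cA_U=\cA\cap X_U\cA' ,
\]
and let $R_U$ project onto the span of the $\varphi_S$ with $S\in\cS_U$. Then $C\subseteq I_U$ and
$\cS_U\subseteq\cS^+$. The space $\cA_U$ consists of the vectors $v$ that live on $I_U$ and satisfy
$R_Uv=0$. The linear \emph{repair map}
\[
  \rep_U(v)=v-hR_U(R_UhR_U)^{-1}R_Uv
\]
sends every vector that lives on $I_U$ into $\cA_U$. Since $h^2/\omega=h$, Lemma~\ref{iso} gives
\begin{equation}\label{repair}
  |v-\rep_U(v)|_\omega^2=v\T R_U(R_UhR_U)^{-1}R_Uv\le2^{n+1}\|R_Uv\|^2 .
\end{equation}

Now let $\alpha,\beta\ge0$ satisfy
\begin{equation}\label{coupling}
  \tau'=\tau+\alpha-\beta,\qquad \kappa\le\gamma:=\alpha+\beta\le\lambda+2\kappa .
\end{equation}
Choose a random pair $(A,A')$ as follows. Independently, each $i\in[n]$ lies in $A'\setminus A$,
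$A\setminus A'$ or $A\cap A'$ with probabilities $\alpha$, $\beta$ and $\tau-\beta$, and otherwise in
neither set. Then $A$ has law $\omega$ and $A'$ has law $\omega'$. Put $U=A\oplus A'$ and
\[
  \ell=\big\lceil\gamma\,(n+2w/\min\{\tau,\tau'\})\big\rceil\le4K .
\]
Exchanging $(\tau,\alpha)$ with $(\tau',\beta)$ exchanges $A$ with $A'$ and preserves $\ell$.

\begin{lemma}\label{drift}
Conditioned on any value $A\in I$, the probability that $|U|>\ell$ or $A'\notin I'$ is small.
\end{lemma}

\begin{proof}
Write $|A|=\tau n+y$ with $|y|\le w$. Given $A$, the elements outside $A$ are flipped independently
with probability $\alpha/(1-\tau)$, and those inside with probability $\beta/\tau$. Hence
\[
  \Ex|U|\le\gamma(n+w/\tau)\le\min\{2\gamma n,\ \ell-\gamma w\},\qquad
  \Ex|A'|=\tau'n+y\Big(1-\frac{\alpha}{1-\tau}-\frac\beta\tau\Big).
\]
The last bracket lies in $[0,1-\gamma]$. Both $|U|$ and $|A'|$ have variance at most $\Ex|U|$, and
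each bad event requires a deviation of at least $\gamma w$. Apply \eqref{bern}.
\end{proof}

\section{Exact transport of small errors}

In this section $\tau'=\tau+\lambda(1-2\tau)$. Let $V$ be a random set that contains each element
independently with probability $\lambda$. Let $q_V$ be its law, and put $\Phi(Y)=\Ex\,X_VYX_V$. Then
$\Phi(\omega)=\omega'$. This is the coupling \eqref{coupling} with $\alpha=\lambda(1-\tau)$ and
$\beta=\lambda\tau$, so Lemma~\ref{drift} applies to $V$.

For short $V$, let $P_V$ be the projector onto $\omega^{-1/2}\cA_V$. For all other $V$, let $P_V=0$.

\begin{lemma}\label{mostly}
There is a small $\epsilon$ such that $\Ex(P-P_V)\preceq\epsilon P$.
\end{lemma}

\begin{proof}
Take $v\in\cA$ with $|v|_\omega=1$. The probability that $V$ is not short is small. So it suffices
to show that the squared $|\cdot|_\omega$-distance from $v$ to $\cA_V$ has small expectation, where
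all expectations in this proof are restricted to short $V$.

Put $v_V=1_{I_V}v$. By Lemma~\ref{drift}, $\Ex|v-v_V|_\omega^2$ is small. Next,
$\rep_V(v_V)\in\cA_V$, and \eqref{repair} and \eqref{bessel} give
\[
  |v_V-\rep_V(v_V)|_\omega^2\le2^{n+2}\|R_Vv\|^2+8\,|v-v_V|_\omega^2 .
\]
Since $Rv=0$,
\[
  \Ex\|R_Vv\|^2\le\sum_{S\in\cS^+\setminus\cS}\langle\varphi_S,v\rangle^2\,\Pr[S\oplus V\in\cS'].
\]
If $S\notin\cS$, then $\big||S|-n/2\big|\le n/2-\tau n+w$, and therefore
\[
  \big|\Ex|S\oplus V|-n/2\big|=(1-2\lambda)\big||S|-n/2\big|\le(n/2-\tau'n+w)-2\lambda w ,
\]
where this last expectation is over all $V$. So $S\oplus V\in\cS'$ requires a deviation of at least
$2\lambda w$, which has small probability by \eqref{bern}. By \eqref{bessel}, $2^n\Ex\|R_Vv\|^2$ is
small.
\end{proof}

\begin{lemma}\label{transport}
There are a small $\delta$ and a linear map $\cT$, from symmetric matrices supported on $\cA$ to
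symmetric matrices supported on $\cA'$, such that $\|\cT Z\|_{\omega'}\le(1+\delta)\|Z\|_\omega$ and
\[
  \sigma+\sigma'\ \xrightarrow{\ 8K\ }\ (\sigma-Z)+(\sigma'+\cT Z)
  \qquad\text{whenever }\|Z\|_\omega\le1/4 .
\]
\end{lemma}

\begin{proof}
On symmetric matrices $Y=PYP$, define $\Lambda(Y)=\Ex P_VYP_V$. Then
\[
  Y-\Lambda(Y)=\Ex\big[(P-P_V)Y+Y(P-P_V)-(P-P_V)Y(P-P_V)\big],
\]
which has norm at most $3\epsilon\|Y\|$ by Lemma~\ref{mostly}. So $\Lambda$ is invertible, and its
inverse has norm at most $1+\delta:=(1-3\epsilon)^{-1}$. Given $Z$, put
\[
  Y=\Lambda^{-1}(\omega^{-1/2}Z\omega^{-1/2}),\qquad Z_V=\omega^{1/2}P_VYP_V\omega^{1/2},\qquad
  \cT Z=\Ex\,X_VZ_VX_V .
\]
Then $\Ex Z_V=Z$. For short $V$, the matrix $Z_V$ is supported on $\cA_V$, so $\cT Z$ is supported
on $\cA'$. Also $\pm Z_V\preceq\|Y\|\sigma\preceq\|Y\|\omega$. Since $\Phi(\omega)=\omega'$, we get
$\pm\cT Z\preceq\|Y\|\omega'$, which is the norm bound.

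Suppose $\|Z\|_\omega\le1/4$, so that $\|Y\|\le1/2$. Let $\bar q$ be the probability that $V$ is
short, and put
\[
  B=\sigma'+(1-\bar q/2)\sigma-Z,\qquad \Sigma=\tfrac12\sum_{V\text{ short}}q_VX_V\sigma X_V .
\]
By \eqref{dominate}, both $B$ and $B+\cT Z$ are positive semidefinite. We use \eqref{round} twice.
First, apply $X_V$ to $q_V(\sigma/2+Z_V)\succeq0$ for every short $V$, while $B$ waits. This converts
$\sigma+\sigma'$ into $\Sigma+\cT Z+B$. Second, apply $X_V$ to the summand of $\Sigma$ indexed by $V$,
while $B+\cT Z$ waits. The result is $\bar q\sigma/2+B+\cT Z=\sigma+\sigma'-Z+\cT Z$.
\end{proof}

At the end of the path, the harmful part of an error can be removed altogether.

\begin{lemma}\label{finish}
Let $\tau=1/2$. If $E$ is symmetric and supported on $\cA$, with $\|E\|_\omega\le n^{-2}$, then
\[
  \sigma+E\ \xrightarrow{\ 8K\ }\ \sigma+\tfrac12(E+FEF).
\]
\end{lemma}

\begin{proof}
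Here $\tau'=\tau$ and $\omega=2^{-n}\Id$. The space $\cA_V=\cA\cap X_V\cA$ is invariant under $X_V$,
so $P_V$ commutes with $X_V$. For any symmetric $Y$, write $Y_V=X_VYX_V$. Then
$\cT\Lambda(PYP)=\Ex P_VY_VP_V$, and
\[
  P\Phi(Y)P-\cT\Lambda(PYP)=\Ex\big[(P-P_V)Y_VP+P_VY_V(P-P_V)\big].
\]
By Cauchy--Schwarz and Lemma~\ref{mostly}, the right side has norm at most $2\sqrt\epsilon\|Y\|$.
Since $\Lambda$ is within $3\epsilon$ of the identity map,
\[
  \|P\Phi(Y)P-\cT(PYP)\|\le3\sqrt\epsilon\,\|Y\| .
\]
Let $Z$ be symmetric and supported on $\cA$. Taking $Y=\Phi^s(Z)$ for $s=0,\dots,n-1$, we obtain
\[
  \|P\Phi^n(Z)P-\cT^nZ\|\le6n\sqrt\epsilon\,\|Z\| .
\]

In the coordinates $x$, the map $\Phi^n$ multiplies the entry $(x,y)$ by $(1-2\lambda)^{nk}$, where
$k$ is the Hamming distance between $x$ and $y$. If $Z$ has zero diagonal, a row-sum estimate gives
$\|\Phi^n(Z)\|\le((1+e^{-2K})^n-1)\|Z\|$. Hence $\|\cT^nZ\|\le\|Z\|/2$ for such $Z$. Moreover $\cT$
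preserves diagonals, because conjugation by $X_V$ does.

Take $Z=(E-FEF)/2$. It has zero diagonal, and it is supported on $\cA$ because $F\cA=\cA$. The
series $G=\sum_{s\ge0}\cT^sZ$ therefore converges, with $G-\cT G=Z$ and
$\|G\|_\omega\le4n\|Z\|_\omega\le4/n$. Apply Lemma~\ref{transport} to $4G$ and divide by $4$. This
converts $\sigma/2$ into $\sigma/2-Z$. Meanwhile $\sigma/2+E\succeq0$ waits.
\end{proof}

\section{Fast approximate steps}

The random flips of Section~4 are too slow to move the standard matrices themselves, since they
spend $K$ queries to increase $\tau n$ by only $(1-2\tau)K$. We now allow any coupling
\eqref{coupling}. When $\beta$ is tiny, almost every query increases $\tau n$ by one.

Fix $\tau,\tau',\alpha,\beta,\gamma,\ell$ as in Section~3.3. In this section $U$ ranges over the sets
of size at most $\ell$. Let $p_U=\gamma^{|U|}(1-\gamma)^{n-|U|}$ be the probability that
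$A\oplus A'=U$, and let $\nu_U$ be the law of $A$ given this event. The function $\nu_U$ depends only
on $|A|$ and $A\cap U$. Since $p_U\nu_U\le\omega$ and $p_U\ge n^{-O(K)}$, we have
$\nu_U\le n^{O(K)}\omega$. Consequently $m_U=\nu_U1_{I_U}$ and $h_U=\nu_U1_C$ are admissible, and
$1-\tr h_U$ is negligible. Define
\[
  \mu_U=p_U\cut(m_U,\cS_U).
\]
This matrix is positive semidefinite and supported on $\cA_U$.

The $\mu_U$ do not add up to $\sigma$. The deficit has low rank, but it need not be small in norm.
The next lemma shows that $\ell$ queries can spread it out until it is small.

\begin{lemma}\label{deficit}
There are matrices $\theta_V\succeq0$, indexed by the sets $V$ of size $\ell$ and supported on
$\cA_V$, such that
\[
  \Big\|\sum_U\mu_U+\sum_V\theta_V-\sigma\Big\|_\omega\qquad\text{and}\qquad
  \Big\|\sum_VX_V\theta_VX_V\Big\|_{\omega'}
\]
are both small.
\end{lemma}

\begin{proof}
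\textbf{Step 1: the deficit.} Write $\approx$ for equality up to a matrix that is small in
$\|\cdot\|_\omega$. By Lemma~\ref{drift}, $\sum_Up_Um_U\approx\omega1_I$. By the same lemma,
$\bar h=\sum_Up_Uh_U$ equals $h$ up to a pointwise factor $1-\text{small}$, and $\bar p=\sum_Up_U$ is
$1-\text{small}$. From \eqref{cutapprox},
\[
  \sigma-\sum_U\mu_U\approx2^n\sum_Up_Uh_UR_Uh_U-2^nhRh .
\]
Since $\|2^nhRh\|_\omega\le2$ by \eqref{factor}, we also have
$2^nhRh\approx2^n(\bar hRh+hR\bar h-\bar p\,hRh)$. Hence
\begin{equation}\label{def}
  \sigma-\sum_U\mu_U\approx2^n\sum_Up_U\big[(h_U-h)R(h_U-h)+h_U(R_U-R)h_U\big].
\end{equation}

\textbf{Step 2: splitting the deficit.} For $S\in\cS_U$, put $g_{U,S}=h_U-h$ if $S\in\cS$, and
$g_{U,S}=h_U$ otherwise. Let $r(\cdot|S)$ be the uniform distribution on the $\ell$-element subsets
of the larger of $S$ and $[n]\setminus S$. If $r(V|S)>0$, then
\begin{equation}\label{inward}
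  d(S\oplus V)=d(S)+\ell<\tau n-w+9K\le\tau n-w/2 .
\end{equation}
For each triple $(U,V,S)$ with $S\in\cS_U$ and $r(V|S)>0$, define
\[
  z_{U,V,S}=\big(2^np_U\,r(V|S)\big)^{1/2}\,g_{U,S}\,\varphi_S .
\]
These vectors live on $C$. Put $\tilde\theta_V=\sum_{U,S}z_{U,V,S}z_{U,V,S}\T$. Then
$\sum_V\tilde\theta_V$ is exactly the right side of \eqref{def}.

Group the vectors into $n^{O(K)}$ \emph{blocks}, according to $U$, to $V$, and to whether $S\in\cS$.
The vectors of a block are the columns of a matrix $2^{n/2}gJ$. Here $g$ is their common admissible
function, and the columns of $J$ are multiples of distinct vectors $\varphi_S$, with $\|J\|\le1$.

\textbf{Step 3: exact support.} Consider one block. By Lemma~\ref{iso}, $2^nR_VgJ$ is negligibly
close to $(\tr g)R_VJ$. There are two cases.

\emph{Case 1: the block has $S\in\cS$.} Then $\tr g=\tr h_U-\tr h$ is negligible.

\emph{Case 2: the block has $S\notin\cS$.} Since $\ell\ge|\tau'-\tau|n$, we have
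$d(S\oplus V)\ge\tau n-w+\ell\ge\tau'n-w$. So $S\notin\cS_V$, and $R_VJ=0$.

In both cases $\|2^nR_VgJ\|$ is negligible. By \eqref{repair}, applying $\rep_V$ changes the matrix
$2^{n/2}gJ$ by some $\Delta$ for which $\|\omega^{-1/2}\Delta\|$ is negligible. Also
$\|\omega^{-1/2}2^{n/2}gJ\|\le n^{O(K)}$ by \eqref{factor}. Define
\[
  \theta_V=\sum_{U,S}\rep_V(z_{U,V,S})\rep_V(z_{U,V,S})\T .
\]
This matrix is positive semidefinite and supported on $\cA_V$, and
$\sum_V\|\theta_V-\tilde\theta_V\|_\omega$ is negligible. With \eqref{def}, this proves the first
claim. As $\omega\le n^{O(K)}\omega'^{\,V}$ on $I$, it suffices to prove the second claim for
$\tilde\theta_V$.

\textbf{Step 4: spreading.} The number $\|\sum_VX_V\tilde\theta_VX_V\|_{\omega'}$ equals the norm of
the Gram matrix of the vectors
\begin{equation}\label{real}
  \omega'^{-1/2}X_Vz_{U,V,S}=\big(2^np_U\,r(V|S)\big)^{1/2}\,\omega'^{-1/2}g_{U,S}^V\,\varphi_{S\oplus V}.
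\end{equation}
For a function $g$, write $\vec g=\sum_Ag(A)e_A$. We compare \eqref{real} with the vectors
\begin{equation}\label{model}
  \big(p_U\,r(V|S)\big)^{1/2}\,\big(\omega'^{-1/2}X_V\vec g_{U,S}\big)\otimes e_{S\oplus V}.
\end{equation}
Take two blocks, with data $(g,V)$ and $(\hat g,\hat V)$. The function $g^V\hat g^{\hat V}/\omega'$ is
admissible, and all the sets $S\oplus V$ lie in $\cS^+$ by \eqref{inward}. By Lemma~\ref{iso}, the
corresponding submatrices of the Gram matrices of \eqref{real} and \eqref{model} differ negligibly in
norm. There are $n^{O(K)}$ pairs of blocks, so the two full Gram matrices also differ negligibly.

Vectors \eqref{model} with different values of $S'=S\oplus V$ are orthogonal. Fix $S'$. For a
function $g\ge0$ with $\tr g\le1$, Cauchy--Schwarz gives $\vec g\,\vec g\T\preceq g$. Hence, for each
$S$,
\[
  \sum_{U:\,S\in\cS_U}p_U\,\vec g_{U,S}\,\vec g_{U,S}\T\preceq\sum_Up_U(2h_U+2h)\preceq4h .
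\]
So the part of the Gram matrix that belongs to $S'$ has norm at most
\begin{equation}\label{twofactors}
  4\Big(\sum_Vr(V|S'\oplus V)\Big)\cdot\max_{A\in C,\ |V|=\ell}\frac{\omega(A)}{\omega'(A\oplus V)},
\end{equation}
where the sum is over the sets $V$ that occur with $S'$.

Each such $V$ is a subset of the smaller of $S'$ and $[n]\setminus S'$. Put $k=d(S')-\ell$. By
\eqref{inward}, the sum is at most
\[
  \binom{k+\ell}{\ell}\Big/\binom{n-k}{\ell}\le\Big(\frac{k+\ell}{n-k}\Big)^{\ell}
  \le\Big(\frac{\tau}{1-\tau}\Big)^{\ell}\exp\Big(-\frac{\ell w}{2\tau n}\Big).
\]
For the maximum, use $\omega(A)\le(\frac{1-\tau}{\tau})^\ell\omega(A\oplus V)$ and apply \eqref{ratio}
to $A\oplus V$. Since $|\tau-\tau'|\le\ell/n$ and $w/100+5K\le w/50$, the maximum is at most
\[
  \Big(\frac{1-\tau}{\tau}\Big)^{\ell}\exp\Big(\frac{\ell w}{10\tau n}\Big).
\]
Thus \eqref{twofactors} is at most $4\exp(-2\ell w/(5\tau n))\le4\exp(-4\kappa w/5)$, which is small.
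\end{proof}

After the queries there is a second deficit, relative to $\sigma'$. We fill it by using the same
lemma backwards in time.

\begin{lemma}\label{step}
There are symmetric matrices $E$ and $E'$, supported on $\cA$ and $\cA'$ respectively, such that
$\|E\|_\omega$ and $\|E'\|_{\omega'}$ are small and
\[
  \sigma+E\ \xrightarrow{\ \ell\ }\ \sigma'+E' .
\]
\end{lemma}

\begin{proof}
Let $\mu'_U$ and $\theta'_V$ be the matrices obtained after exchanging $(\tau,\alpha)$ with
$(\tau',\beta)$. This exchange replaces $\nu_U$, $I_U$, $\cS_U$ and $\cA_U$ by $\nu_U^U$,
$I_U\oplus U$, $\cS_U\oplus U$ and $X_U\cA_U$. Hence $\mu'_U=X_U\mu_UX_U$. Put
$\theta_U=\theta'_U=0$ for $|U|<\ell$, and
\[
  \rho_U=\mu_U+\theta_U+X_U\theta'_UX_U .
\]
Each $\rho_U$ is positive semidefinite and supported on $\cA_U$. Apply Lemma~\ref{deficit} in both
directions. It shows that $E=\sum_U\rho_U-\sigma$ is small in $\|\cdot\|_\omega$, and that
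\[
  E'=\sum_UX_U\rho_UX_U-\sigma'=\sum_U\big(\mu'_U+\theta'_U+X_U\theta_UX_U\big)-\sigma'
\]
is small in $\|\cdot\|_{\omega'}$. The conversion is \eqref{round}.
\end{proof}

\section{Almost all Boolean functions}

We can now prove the main result.

\begin{theorem}\label{main}
For sufficiently large $n$, all but an $\exp(-2^{n^{3/5}})$ fraction of the functions
$f:\{0,1\}^n\to\{0,1\}$ satisfy
\[
  Q_E(f)\le\frac n2+O(n^{4/5}\log^2n).
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{typical}, it suffices to treat a typical $f$. Put
\[
  \tau_0=w/n,\qquad \tau_{j+1}=\tau_j+\lambda(1-2\tau_j),\qquad M=\lceil2\lambda^{-1}\ln n\rceil .
\]
Then $0\le1-2\tau_M\le n^{-4}$. Let $\omega_j,\cA_j,\sigma_j$ be the objects associated with
$\tau_j$. A \emph{$j$-error} is a symmetric matrix supported on $\cA_j$ that is small in
$\|\cdot\|_{\omega_j}$.

\textbf{The steps.} For $0\le j<M$, apply Lemma~\ref{step} with $\alpha=\tau_{j+1}-\tau_j+\kappa$ and
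$\beta=\kappa$. We obtain a $j$-error $E_j$, a $(j+1)$-error $E'_j$, and a conversion
\begin{equation}\label{stepj}
  \sigma_j+E_j\ \xrightarrow{\ \ell_j\ }\ \sigma_{j+1}+E'_j,\qquad
  \ell_j\le(\tau_{j+1}-\tau_j)(n+2w/\tau_j)+6\kappa n+1 .
\end{equation}
Put $t_j=\ell_0+\dots+\ell_{j-1}$. Since $\tau_{j+1}\le2\tau_j$, we have
$\sum_j(\tau_{j+1}-\tau_j)/\tau_j\le2\ln n$. Therefore
\begin{equation}\label{time}
  t_M\le n/2+4w\ln n+M(6\kappa n+1)=n/2+O(n^{4/5}\log^2n).
\end{equation}

\textbf{The errors.} Let $\cT_j$ be the map of Lemma~\ref{transport} for $\tau_j$, and put
$N=3(M+1)$. Define
\begin{equation}\label{Zj}
  Z_j=\cT_{j-1}Z_{j-1}+N(E'_{j-1}-E_j)\qquad(0\le j\le M),
\end{equation}
where $E_M=0$ and terms with index $-1$ are zero. Since $M,N\le n$ and $(1+\delta)^M\le2$, each $Z_j$
is a $j$-error.

\textbf{The schedule.} We claim that
\begin{equation}\label{claim}
  N\sigma_0\ \xrightarrow{\ t_M+12K\ }\ N\sigma_M+Z_M .
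\end{equation}
We keep the total matrix as a sum of conversions in progress and of waiting matrices
$W_0,\dots,W_M$. Time is measured in queries. Initially $W_0=N\sigma_0$ and the other $W_j$ are zero.
For each $0\le j<M$ we run three conversions.
\begin{enumerate}
\item[1)] At time $t_j$, start \eqref{stepj} multiplied by $3(M-j)$. Its input is subtracted from
$W_j$, and at time $t_{j+1}$ its output is added to $W_{j+1}$.
\item[2)] At time $t_{j+1}$, subtract $\sigma_j$ from $W_j$ and $\sigma_{j+1}$ from $W_{j+1}$, and
apply Lemma~\ref{transport}. At time $t_{j+1}+8K$, add $\sigma_j-Z_j$ to $W_j$ and
$\sigma_{j+1}+\cT_jZ_j$ to $W_{j+1}$.
\item[3)] At time $t_j+12K$, start \eqref{stepj} multiplied by $3(j+1)$. Its input is subtracted from
$W_j$, and at time $t_{j+1}+12K$ its output is added to $W_{j+1}$.
\end{enumerate}
Conversions can be added, so the schedule is valid provided that every $W_j$ is positive semidefinite
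while it waits.

Since $\ell_j\le4K$, all changes to $W_j$ take place in the interval $[t_j,t_j+12K]$. At time $t_j$,
the conversions of type 1) leave $3\sigma_j$ plus a $j$-error in $W_j$. Those of type 2) borrow at
most $2\sigma_j$, and they return it, up to a $j$-error, by time $t_j+12K$. So during this interval
$W_j$ equals $c\sigma_j$ plus a $j$-error with $c\ge1$, and it is positive semidefinite by
\eqref{dominate}. After time $t_j+12K$, for $j<M$,
\[
  W_j=N(\sigma_j+E'_{j-1})-N(\sigma_j+E_j)+\cT_{j-1}Z_{j-1}-Z_j=0
\]
by \eqref{Zj}. The same count gives $W_M=N\sigma_M+Z_M$. This proves \eqref{claim}.

\textbf{The beginning and the end.} We have
$\sigma_0=\sum_{|U|\le2w}\omega_0(U)X_Ue_\emptyset e_\emptyset\T X_U$. By \eqref{round}, $N\sigma_0$
is reached from a positive multiple of $e_\emptyset e_\emptyset\T$ with $\lfloor2w\rfloor$ queries.

Let $\omega_*,\cA_*,\sigma_*$ be associated with $\tau=1/2$. The numbers $n/2\pm w$ are at distance
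$1/4$ from the integers, so $\cA_M=\cA_*$. Also $\omega_M=(1+O(n^{-3}))\omega_*$ pointwise. Using
\eqref{dominate} for both parameters, we get $\|\sigma_M-\sigma_*\|_{\omega_*}=O(n^{-3})$. Hence
\[
  N\sigma_M+Z_M=N(\sigma_*+E),
\]
where $E$ is supported on $\cA_*$ and $\|E\|_{\omega_*}\le n^{-2}$. By Lemma~\ref{finish}, another $8K$
queries give $N(\sigma_*+\frac12(E+FEF))$, which commutes with $F$. Lemma~\ref{bss} now yields
$Q_E(f)\le2w+t_M+20K$, and \eqref{time} completes the proof.
\end{proof}

\begin{corollary}
All but an $O(2^{-n/2})$ fraction of the $n$-bit Boolean functions satisfy $D(f)=n$ and
\[
  \frac n2\le Q_E(f)\le\frac n2+O(n^{4/5}\log^2n).
\]
\end{corollary}

\begin{proof}
The multilinear polynomial of $f$ has degree $\deg(f)=n$ unless $f$ agrees with the parity function
on exactly half of the inputs. That happens with probability
$\binom{2^n}{2^{n-1}}2^{-2^n}\le2^{-n/2}$. The inequalities $D(f)\ge\deg(f)$ \cite{BdW02} and
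$Q_E(f)\ge\deg(f)/2$ \cite{BBC01} give the lower bounds, and Theorem~\ref{main} gives the upper bound.
\end{proof}

\section{Conclusion}

We have shown that almost all $n$-bit Boolean functions have exact quantum query complexity
$(1/2+o(1))n$. The saving of one query established in \cite{AGZ14} is thus, for almost all functions,
a saving of asymptotically half of the queries. In view of \cite{ABSW13}, allowing a constant error
probability saves only $o(n)$ further queries for these functions.

The exact second-order term remains open. We have no reason to believe that the exponent $4/5$ is
optimal. Our algorithm is efficient only in its number of queries, and we have not exhibited an
explicit typical function. Finally, Theorem~\ref{main} says nothing about individual atypical
functions, for which the bound of \cite{AGZ14} still applies. It would be interesting to describe the
functions whose exact quantum query complexity exceeds $cn$ for a constant $c>1/2$.

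\begin{thebibliography}{99}

\bibitem{Amb13} A. Ambainis, Superlinear advantage for exact quantum algorithms, in: Proc. 45th STOC,
2013, pp. 891--900.

\bibitem{ABSW13} A. Ambainis, A. Ba\v ckurs, J. Smotrovs, R. de Wolf, Optimal quantum query bounds for
almost all Boolean functions, in: Proc. 30th STACS, 2013, pp. 446--453. arXiv:1208.1122.

\bibitem{AGZ14} A. Ambainis, J. Gruska, S. Zheng, Exact quantum algorithms have advantage for almost
all Boolean functions, arXiv:1404.1684, 2014.

\bibitem{BSS03} H. Barnum, M. Saks, M. Szegedy, Quantum query complexity and semi-definite
programming, in: Proc. 18th IEEE Conference on Computational Complexity, 2003, pp. 179--193.

\bibitem{BBC01} R. Beals, H. Buhrman, R. Cleve, M. Mosca, R. de Wolf, Quantum lower bounds by
polynomials, J. ACM 48 (2001) 778--797.

\bibitem{BY23} A. Belovs, D. Yolcu, One-way ticket to Las Vegas and the quantum adversary,
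arXiv:2301.02003, 2023.

\bibitem{BdW02} H. Buhrman, R. de Wolf, Complexity measures and decision tree complexity: a survey,
Theoret. Comput. Sci. 288 (2002) 21--43.

\bibitem{vD98} W. van Dam, Quantum oracle interrogation: getting all information for almost half the
price, in: Proc. 39th FOCS, 1998, pp. 362--367.

\bibitem{MJM15} A. Montanaro, R. Jozsa, G. Mitchison, On exact quantum query complexity, Algorithmica
71 (2015) 775--796. arXiv:1111.0475.

\bibitem{dPM95} V. H. de la Pe\~na, S. J. Montgomery-Smith, Decoupling inequalities for the tail
probabilities of multivariate $U$-statistics, Ann. Probab. 23 (1995) 806--816.

\bibitem{RS26} S. Rajagopalan, N. Saurabh, On non-deterministic representation of Boolean functions,
arXiv:2611.11966, 2026.

\bibitem{Tro12} J. A. Tropp, User-friendly tail bounds for sums of random matrices, Found. Comput.
Math. 12 (2012) 389--434.

\bibitem{XXZW26} G. Xu, S. Xue, H. Zhang, M. Wu, Estimating exact quantum query complexity: bounds and
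NP-hardness, arXiv:2612.09507, 2026.

\bibitem{Ye26} Z. Ye, Separations between randomized and exact quantum query complexity for Boolean
functions, arXiv:2611.21189, 2026.

\end{thebibliography}
\end{document}
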